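\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Semi-Poisson Statistics for Toeplitz Band Matrices]{Semi-Poisson Statistics of Eigenvalues for Random Toeplitz Band and Related Matrices}
\author{Claude}
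\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an $n\times n$ random Hermitian Toeplitz band matrix with independent, smoothly distributed entries, whose bandwidth tends to infinity no faster than a small power of $n$. We determine its local eigenvalue statistics at every energy $E$. The limit is the renewal process with gaps $\theta X+(1-\theta)X'$, where $X,X'$ are independent standard exponential variables and $\theta$ is the standard normal distribution function at $E$. At $E=0$ this is the semi-Poisson process, with spacing density $4se^{-2s}$, which Bogomolny observed numerically for full Toeplitz matrices. At every other energy it is a different process. The proof rests on a universality theorem for orthogonal Cauchy matrices with random phases, obtained from a Pfaffian formula and an exactly solvable self-dual ensemble.
\end{abstract}

\maketitle

\section{Introduction and main results}

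Few classes of matrices have been studied as thoroughly as Toeplitz matrices; the books \cite{GS,BG} describe the deterministic theory. Bai \cite{bai} asked what their spectrum looks like when the entries are independent. The limiting eigenvalue distribution was found by Bryc, Dembo and Jiang \cite{bdj} and by Hammond and Miller \cite{hm}. For band matrices with a growing but sublinear bandwidth it is Gaussian \cite{kargin,LW}. After Chatterjee \cite{chatterjee} had treated Gaussian entries, Liu, Sun and Wang \cite{LSW} proved a central limit theorem for polynomial linear statistics of symmetric and Hermitian Toeplitz band matrices. From the size of the fluctuations they inferred that the eigenvalues are far less correlated than those of a Wigner matrix. Sen and Vir\'ag \cite{SV} found the asymptotics of the top eigenvalue. None of these results describes neighbouring eigenvalues in the bulk, which are the subject of this paper.

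The literature on that question is numerical or heuristic. Spacings of real symmetric Toeplitz matrices look Poissonian \cite{hm}. For Hermitian ones, Bogomolny \cite{B20} found a close fit to the \emph{semi-Poisson} process of \cite{BGeS}, the renewal process with spacing density $4se^{-2s}$. This process has level repulsion, like the Wigner--Dyson ensembles, but its gaps are independent. Bogomolny and Giraud \cite{BoG} supported the fit by a Wigner-type surmise. The same law is seen numerically for the unitary Cauchy matrices with random phases that arise from barrier billiards \cite{B21}. There only the level compressibility has been calculated \cite{B22,B25}. To our knowledge, no limit theorem has been published for the bulk local statistics of random Toeplitz matrices with growing bandwidth.

Our model is the Hermitian band ensemble of \cite[Section 6.1]{LSW}, with a random diagonal and a smooth entry distribution. We assume that
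\begin{equation}\label{entries}
a_0,\quad \sqrt2\re a_k,\quad \sqrt2\im a_k\qquad(k\ge1)
\end{equation}
are i.i.d.\ real random variables with mean $0$, variance $1$ and finite third absolute moment, and that their density is absolutely continuous with an integrable derivative. Put $a_{-k}=\bar a_k$. For a bandwidth $b_n$, let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of
\[
A_n=\frac1{\sqrt{2b_n+1}}\big(a_{i-j}\mathbf 1_{|i-j|\le b_n}\big)_{i,j=1}^n .
\]
Write $\varrho(E)=e^{-E^2/2}/\sqrt{2\pi}$. For $0<\theta<1$, let $\mathcal R_\theta$ be the stationary renewal process on $\R$ whose gaps have the law of $\theta X+(1-\theta)X'$, with $X,X'$ independent standard exponential variables.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that the following holds. Assume \eqref{entries}, $b_n\to\infty$ and $b_n\le n^c$. Then for every $E\in\R$,
\[
\sum_{j=1}^n\delta_{n\varrho(E)(\lambda_j-E)}\longrightarrow\mathcal R_\theta,
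\qquad \theta=\int_{-\infty}^E\varrho(x)\,dx,
\]
in distribution for the vague topology as $n\to\infty$.
\end{theorem}

\begin{coro}
The probability that $A_n$ has no eigenvalue in $[E,E+s/(n\varrho(E))]$ tends to
\[
\frac{\theta^2e^{-s/\theta}-(1-\theta)^2e^{-s/(1-\theta)}}{2\theta-1}\quad(E\ne0),
\qquad (1+s)e^{-2s}\quad(E=0).
\]
In particular, the limit is the semi-Poisson process if and only if $E=0$.
\end{coro}

\begin{remark}
The spacing density of $\mathcal R_\theta$ vanishes linearly at $0$ and has an exponential tail. Its number variance in an interval of length $L$ is asymptotic to $(\theta^2+(1-\theta)^2)L$. Thus the statistics are neither Poisson nor Wigner--Dyson at any energy. The theorem does not cover the full matrices, $b_n=n-1$, that were simulated in \cite{B20}.
\end{remark}

The eigenvalues near $E$ are governed by the set $S$ on which the symbol of $A_n$ is at most $E$, together with one random phase for each endpoint of $S$. This description is familiar from quantum graphs \cite{BaG}. The main work is to show that the local statistics depend on $S$ only through its density $\theta$. We then compute them for one special random set. The idea of reading spectral statistics from a volume-preserving duality comes from Bogomolny, Giraud and Schmit \cite{BGS}, who used the action-angle maps of Ruijsenaars for other ensembles.

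Section \ref{model} introduces the model with random phases. Its limit theorem is proved in Sections \ref{transfer}--\ref{solvable} and applied to Toeplitz matrices in Section \ref{toeplitz}. Section \ref{extensions} concerns related models.

\section{Cauchy matrices with random phases}\label{model}

\begin{definition}
Let $\T=\R/2\pi\mathbb Z$.

(1) A \emph{configuration} is a union $S\subset\T$ of $m$ disjoint closed arcs. Their $2m$ endpoints $x_j$ are the \emph{nodes}. Put $\sigma=1-2\cdot\mathbf 1_S$. Let $s_j=\pm1$ be the sign of the jump of $\sigma$ at $x_j$, and $d_j$ the distance from $x_j$ to the nearest other node.

(2) Each node carries an independent uniform \emph{phase} $\phi_j\in\T$ and a \emph{velocity} $v_j\ge0$. We write $V=\diag(v_j)$, $v(I)=\sum_{x_j\in I}v_j$ and $|v|=v(\T)$.

(3) A node is \emph{$K$-regular} if $v_j\le Kd_j$ and
\[
\Big|\int_{x_j}^{x_j+\rho}\sigma\Big|\le\Big(1-\frac1K\Big)|\rho|\qquad\text{for }Kd_j\le|\rho|\le1 .
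\]
The total velocity of the other nodes is denoted by $\mathcal E_K(S,v)$.
\end{definition}

We identify $\T$ with $\R\cup\{\infty\}$ through $x\mapsto\tan((x-x_0)/2)$, called the chart centred at $x_0$, or through a real M\"obius image of this chart. Nodes are always kept finite. Let $Q=Q_+Q_-$ be a real polynomial with sign $\sigma$, where $Q_\pm$ has degree $m$ and vanishes at the nodes with $s_j=\pm1$. For a complex polynomial $g$ of degree less than $m$, define $\alpha,\beta\in\R^{2m}$ by
\begin{equation}\label{ab}
e^{-i\phi_j}g(x_j)\,|Q'(x_j)|^{-1/2}=\alpha_j+is_j\beta_j .
\end{equation}
The phases are \emph{singular} if $\beta=0$ for some $g\ne0$. We then call $\psi=\alpha$ a null vector. If $g$ is read as a binary form, a change of chart multiplies \eqref{ab} only by signs and a common constant. We may therefore change charts freely.

Lagrange interpolation gives
\begin{equation}\label{lagr}
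\sum_j s_j\,g(x_j)\tilde g(x_j)/|Q'(x_j)|=0\qquad(\deg g,\deg\tilde g<m).
\end{equation}
Consider the real matrix $O$ that sends the values of $g|Q'|^{-1/2}$ at the $+$ nodes to its values at the $-$ nodes. It has the Cauchy form $c_kc_j/(x_k-x_j)$, and it is orthogonal by \eqref{lagr}. Put
\[
D_\pm=\diag(e^{2i\phi_j})_{s_j=\pm1},\qquad W=O^TD_-^{-1}OD_+ .
\]
Singular phases are the zeros of $\mathcal D=\det(e^{-i\phi_j}x_j^k,\ e^{i\phi_j}x_j^k)_{j,\,0\le k<m}$, and
\begin{equation}\label{DW}
|\mathcal D|=\Delta_+\Delta_-\,|\det(1-W)|,
\end{equation}
where $\Delta_\pm$ is the modulus of the Vandermonde determinant of the $\pm$ nodes.

Let $\Xi(S,v)$ be the point process of \emph{crossings}, the times $t\in\R$ at which the phases $\phi+tsv=(\phi_j+ts_jv_j)_j$ are singular.

\begin{theorem}\label{phases}
Let $0<\theta<1$, and let $(S,v)=(S_n,v_n)$ be random and independent of the phases. Suppose that
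\begin{equation}\label{weak}
\mathbf 1_S\,dx\to\theta\,dx,\qquad \sum_jv_j\delta_{x_j}\to\tfrac12\,dx
\end{equation}
weakly on $\T$ in probability, and that $\lim_{K\to\infty}\limsup_n\E\min(1,\mathcal E_K)=0$. Then $\Xi(S,v)\to\mathcal R_\theta$ in distribution.
\end{theorem}

Configurations are deterministic until Section \ref{solvable}. Fix $0\le h\in C_c^2(\R)$ and put
\[
\LL(S,v)=\E\exp\Big(-\sum_{t\in\Xi(S,v)}h(t)\Big).
\]

We record a formula for sums over crossings. Up to a unit, $\mathcal D$ has degree one in each $e^{2i\phi_j}$. So the singular phases form a smooth hypersurface outside a set of codimension two. By \eqref{lagr}, any two pairs in \eqref{ab} satisfy $\alpha\cdot\tilde\beta=\tilde\alpha\cdot\beta$. Differentiating the equation $\beta=0$ then shows that the normal to this hypersurface is $(s_j\psi_j^2)_j$. Let $\PP_j$ be the law of the phases after $\phi_j$ has been moved to its singular value, which is a.s.\ unique modulo $\pi$. For every $H\ge0$ that is $\pi$-periodic in the phases,
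\begin{equation}\label{flux}
\E\sum_{t\in\Xi}H(t,\phi+tsv)\frac{\psi_j^2}{\sum_kv_k\psi_k^2}=\frac1\pi\int\E_jH(t,\phi)\,dt ,
\end{equation}
because both sides equal the same surface integral. In particular $\Xi$ has intensity $|v|/\pi$.

Almost surely the map $g\mapsto\beta$ is bijective. Then $\alpha=G\beta$ for a real symmetric matrix $G$. A time $t$ is a crossing exactly when $\beta=\tan(tV)\alpha$ has a nonzero solution. If $\max v_j\to0$, the functions $v_j\cot(tv_j)$ are decreasing and equal $1/t+o(1)$ for bounded $t\neq0$. By the min-max principle, the crossings in a bounded set are then, up to $o(1)$, the reciprocals of the eigenvalues of
\begin{equation}\label{M}
M=V^{1/2}GV^{1/2}.
\end{equation}
When $|v|$ is bounded, the number of eigenvalues of $M$ outside $(-\varepsilon,\varepsilon)$ is tight, by \eqref{flux}. Consequently, a perturbation of $M$ that is small in norm with high probability changes $\LL$ little.

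\section{Transfer matrices}\label{transfer}

For positive random variables we write $X\preceq X'$ if the $L^4$ norm of $\log^+(X/X')$ is bounded independently of the configuration. We write $X\asymp X'$ if also $X'\preceq X$.

\begin{lemma}\label{boole}
Let $\ell,\ell'\in\C^{2m}$ have deterministic norms, and suppose that the flow $\phi\mapsto\phi+ts$ multiplies each of them by a scalar. Then
\[
\PP\big(|\ell^TG\ell'|>\lambda|\ell||\ell'|\big)\le C/\lambda,\qquad |V^{1/2}G\ell|\preceq|v|^{1/2}|\ell| .
\]
\end{lemma}

\begin{proof}
The flow multiplies $\alpha+i\beta$ by $e^{-it}$. It therefore fixes the eigenvectors of $G$ and sends an eigenvalue $\cot\gamma_k$ to $\cot(\gamma_k-t)$. By Boole's lemma, if $t$ is uniform and $c_k\ge0$, then $\sum c_k\cot(\gamma_k-t)$ is Cauchy with scale $\sum c_k$. Polarization gives the first bound. Applying it to $\ell'=V^{1/2}N$, with $N$ an independent standard Gaussian vector, gives $\E|V^{1/2}G\ell|^{1/2}\le C|v|^{1/4}|\ell|^{1/2}$.
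\end{proof}

Write $p^\#(z)=\overline{p(\bar z)}$. The polynomials of degree at most $m$ for which every $e^{-i\phi_j}p(x_j)$ is real a.s.\ form a real plane. Choose a basis $p,q$ with $pq^\#-qp^\#=2iQ$, and set
\[
Y(z)=\frac1{\sqrt{Q(z)}}\begin{pmatrix}p&q\\p^\#&q^\#\end{pmatrix},\qquad
\xi_j=\frac{e^{-i\phi_j}}{|Q'(x_j)|^{1/2}}\binom{q(x_j)}{-p(x_j)}\in\R^2,\qquad
|\xi|_\zeta=|Y(\zeta)\xi| .
\]
A change of basis or chart multiplies $Y$ on the right by a constant. If there are no nodes, $Y$ is constant.

The polynomial $g_j(z)=(p(z),q(z))\xi_j/(z-x_j)$ has $\beta=e_j$; for the $j$th coordinate, differentiate $\im(p\bar q)=Q$. Hence
\begin{equation}\label{loewner}
G_{kj}=\frac{\det(\xi_k,\xi_j)}{x_k-x_j}\qquad(k\ne j).
\end{equation}
Interpolation at the $+$ nodes gives $g(z)/\sqrt{Q(z)}=\ell_z^T(\alpha+i\beta)$ for $\deg g<m$. The vector $\ell_z$ satisfies the hypothesis of Lemma \ref{boole}. The residues of $Q_-/Q_+$ all have the same sign, so
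\[
|\ell_z|^2=\Big|\frac{Q_+}{Q_-}(z)\Big|\,\frac{|\im(Q_-/Q_+)(z)|}{|\im z|}\le\frac1{|\im z|}.
\]
Also $g_j(z)/\sqrt{Q(z)}=((G+i)\ell_z)_j$. Thus, for $\im\zeta>0$,
\begin{equation}\label{mass}
\frac{|\xi_j|_\zeta^2}{|\zeta-x_j|^2}=\frac{|g_j(\zeta)|^2+|g_j(\bar\zeta)|^2}{|Q(\zeta)|},
\qquad
\sum_jv_j\frac{|\xi_j|_\zeta^2}{|\zeta-x_j|^2}\preceq\frac{|v|}{\im\zeta}.
\end{equation}

\begin{lemma}\label{local}
(a) The $L^4$ norm of $\log\|Y(z)Y(\zeta)^{-1}\|$ is at most $C(1+d)$, where $d$ is the hyperbolic distance between $z$ and $\zeta$ after reflection into the upper half-plane.

(b) Suppose two configurations and their phases agree on an open arc $U$. Then $\Gamma=Y^{-1}\tilde Y$ is analytic on $(\C\setminus\R)\cup U$, and $\tilde\xi_k=\pm\Gamma(x_k)^{-1}\xi_k$ for $x_k\in U$. On any compact subset of this domain,
\[
\sup_z\|Y(\zeta)\Gamma(z)\tilde Y(\zeta)^{-1}\|\preceq1 .
\]
The constant depends only on the M\"obius class of the triple formed by $U$, $\zeta$ and the compact set.

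(c) If $\zeta$ is at bounded hyperbolic distance from the geodesic joining $x_j$ and $x_k$, then $|\det(\xi_j,\xi_k)|\asymp|\xi_j|_\zeta|\xi_k|_\zeta$.
\end{lemma}

\begin{proof}
(a) Put $\ell'_\zeta(k)=e^{-2i\phi_k}\ell_\zeta(k)$. Interpolation in $\zeta$ at the $+$ nodes gives
\begin{align*}
\frac{p(z)q(\zeta)-q(z)p(\zeta)}{\sqrt{Q(z)Q(\zeta)}}&=(z-\zeta)\,\ell_z^T(G+i)\ell_\zeta,\\
\frac{p(z)q^\#(\zeta)-q(z)p^\#(\zeta)-2iQ_-(z)Q_+(\zeta)}{\sqrt{Q(z)Q(\zeta)}}&=(z-\zeta)\,\ell_z^T(G+i)\ell'_\zeta .
\end{align*}
By the Schwarz--Pick lemma for $Q_+/Q_-$, the subtracted term has modulus at most $2e^{d/2}$. These formulas and their conjugates give all entries of $Y(z)Y(\zeta)^{-1}$. Now use Lemma \ref{boole}.

(b) The entries of $\Gamma$ have the form $(q^\#\tilde p-q\tilde p^\#)/(2i(Q\tilde Q)^{1/2})$. At a common node the numerator vanishes and the denominator has a simple zero. This proves analyticity, and the formula for $\tilde\xi_k$ follows from $\det\Gamma=1$. The function $\log\|Y(\zeta)\Gamma(z)\tilde Y(\zeta)^{-1}\|$ is subharmonic and nonnegative. On a small disc it is at most a constant times its mean over a larger circle. On that circle, (a) bounds its $L^4$ norm by $C(1+|\log|\im z||)$, which is integrable.

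(c) Delete the two nodes, reversing $\sigma$ between them. Then $g_j,g_k$ is a basis of the new plane of solutions. Up to a constant, the new transfer matrix is
\[
Y(z)\,(\xi_j\ \ \xi_k)\diag(\chi(z),\chi(z)^{-1}),\qquad \chi(z)^2=\frac{z-x_k}{z-x_j}.
\]
Choose $z$ with $\chi(z)=2\chi(\zeta)$. It is at bounded distance from $\zeta$. With $N=Y(\zeta)(\xi_j\ \xi_k)$, part (a) for both configurations gives $\|N\diag(2,\frac12)N^{-1}\|\preceq1$. Hence $\|N\diag(1,0)N^{-1}\|\preceq1$. This last norm equals $|\xi_j|_\zeta|\xi_k|_\zeta/|\det N|$ and is at least $1$.
\end{proof}

The next lemma is the estimate across scales on which the comparison argument depends.

\begin{lemma}\label{decay}
Let $0<\kappa<1$ and $0<r<\frac12$. Suppose that, in some chart, $x_j=0$ and $|\int_0^t\sigma|\le(1-\kappa)|t|$ for $r\le|t|\le\kappa$. Then, with probability at least $1-C_\kappa|\log r|^{-2}$,
\[
r^{1/2-\kappa/8}\le\frac{|\xi_j|_{ir}}{|\xi_j|_i}\le r^{\kappa/8},\qquad
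\|Y(i)Y(ir)^{-1}\|\le r^{-1/2+\kappa/8}.
\]
\end{lemma}

\begin{proof}
We may assume that $r$ is small. The hypothesis prevents $\sigma$ from being constant on $(r,3r/\kappa)$ or on $(\kappa^2/3,\kappa)$. Choose nodes $x_l,x_L$ in these intervals, and nodes $x_{l'},x_{L'}$ in their negatives. Put $\Pi_l=G_{jl}G_{jl'}/G_{ll'}$, and define $\Pi_L$ likewise. By \eqref{loewner} and Lemma \ref{local}(c),
\begin{equation}\label{ratio}
|\xi_j|_{ir}^2/|\xi_j|_i^2\asymp re^X,\qquad X=\log|\Pi_l/\Pi_L| .
\end{equation}

\emph{The mean of $X$.} Let $\tau=\mathcal D/\sqrt\Delta$, where $\Delta$ is the modulus of the Vandermonde determinant of all the nodes. Let $\tau^{ab}$ be the same quantity with $x_a,x_b$ deleted. Since $\E\log|\det(1-W)|=0$, Cramer's rule and \eqref{DW} give
\[
|G_{ab}|=\frac{2}{|x_a-x_b|^{1/2}}\Big|\frac{\tau^{ab}}\tau\Big|,\qquad
\E\log|\tau|=\frac12\sum_{a<b}s_as_b\log|x_a-x_b| .
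\]
For an arc $I$ whose endpoints are nodes, let $\mu_I$ give mass $s_a$ to its interior nodes and $s_a/2$ to its endpoints. Put
\[
\langle I,I'\rangle=\sum_{a\ne b}\mu_I(x_a)\mu_{I'}(x_b)\log|x_a-x_b| .
\]
Deleting the endpoints of $I$ changes $\E\log|\tau|$ by $-\langle I,I^c\rangle$. By additivity in $I$,
\[
\E\log|\Pi_l|=\log2-\frac12\log\Big|\frac{x_lx_{l'}}{x_l-x_{l'}}\Big|-2\big\langle[0,x_l],[x_{l'},0]\big\rangle .
\]
Moreover $\mu_I=\frac12(\sigma\mathbf 1_I)'$. So for disjoint compact intervals, $\langle I,I'\rangle$ is the integral of $\frac14\sigma(t)\sigma(t')(t-t')^{-2}$ over $I\times I'$. It follows that
\[
\E X=-\frac12\log r+\frac12\int_r^\kappa\sigma(-t')\int_0^\kappa\frac{\sigma(t)\,dt}{(t+t')^2}\,dt'+O_\kappa(1).
\]
Integration by parts bounds the inner integral by $(1-\kappa)/t'+r/t'^2+C_\kappa$ in modulus. Therefore
\begin{equation}\label{mean}
\big|\E X+\tfrac12\log r\big|\le\tfrac12(1-\kappa)|\log r|+C_\kappa .
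\end{equation}

\emph{Concentration of $X$.} Call $x_j,x_l,x_{l'},x_L,x_{L'}$ the marked nodes. Around each one take a \emph{core} interval, of length one tenth of the distance to the nearest other marked node. Divide the rest of the circle into $\{|x|\ge2\}$ and $O_\kappa(|\log r|)$ intervals, each no longer than its distance to the marked nodes. We claim that resampling the phases in any one piece $I$ changes $X$ by an amount bounded in $L^4$.

Consider a factor $G_{ab}$ such that $I$ is not the core of $x_a$ or $x_b$. A M\"obius map sends $x_a,x_b$ to $\pm1$ and $I$ into a fixed compact subinterval of $(-1,1)$. In that chart $|G_{ab}|\asymp|\xi_a|_i|\xi_b|_i$. By Lemma \ref{local}(b), both norms change by factors $\asymp1$.

If $I$ is the core of $x_a$, the factors involving $a$ occur in ratios $G_{ab}/G_{ab'}$. Apply Lemma \ref{local}(c) at $\zeta=x_a+i|I|$. The norm $|\xi_a|_\zeta$ cancels, and the other two norms are again controlled by (b). This proves the claim.

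Burkholder's inequality now gives $\E|X-\E X|^4\le C_\kappa|\log r|^2$. With \eqref{ratio} and \eqref{mean}, this proves the first assertion with room to spare in the exponents. For the second, Lemma \ref{local}(c) applies to the basis $\xi_j,\xi_L$ at both $i$ and $ir$. Hence $\|Y(i)Y(ir)^{-1}\|\preceq\max_\pm(|\xi_j|_{ir}/|\xi_j|_i)^{\pm1}$.
\end{proof}

\section{A Pfaffian formula}\label{pfaffian}

In this section $S\subset J=[-1,1]$. We take $Q$ and $p$ monic and $q$ with leading coefficient $-i$, and write $R$ for the resulting transfer matrix. Apply Lemma \ref{local}(b) to $S$ and the empty configuration. It shows that $R$ is analytic on $\hat\C\setminus J$ and that $\sup\|R\|\preceq1$ on compact subsets.

\begin{prop}\label{block}
If $\mathbf 1_{S_n}\to\theta\mathbf 1_J$ weakly and $0<\theta<1$, then $R$ converges in distribution, locally uniformly on $\hat\C\setminus J$. The limit depends only on $\theta$.
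\end{prop}

\begin{proof}
By tightness and analyticity it suffices to consider finitely many real points $y>1$.

\emph{Step 1: the zeros of $p$.} Monic polynomials $p$ correspond almost everywhere bijectively to phases modulo $\pi$. If $\zeta_1,\dots,\zeta_m$ are the zeros of $p$, then $\phi_j=\sum_k\arg(x_j-\zeta_k)$. So the density of the zeros is proportional to the modulus of the Cauchy determinant
\[
\det\big((x_j-\zeta_k)^{-1},\ (x_j-\bar\zeta_k)^{-1}\big).
\]
Let $w_k$ be whichever of $\zeta_k,\bar\zeta_k$ lies in the upper half-plane $\C_+$, and let $\epsilon_k=\sgn\im\zeta_k$. The $\epsilon_k$ are independent fair signs, independent of the $w_k$. Put
\[
F=pp^\#/Q,\qquad \Phi=\tfrac12(q/p+q^\#/p^\#).
\]
The function $F$ depends only on the $w_k$. We have $q/p=\Phi-i/F$ and $q^\#/p^\#=\Phi+i/F$, which determines the residues of $\Phi$. For real $y>1$ we obtain
\begin{equation}\label{Rformula}
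\begin{gathered}
R_{11}(y)=\sqrt{F(y)}\,e^{i\sum_k\epsilon_k\arg(y-w_k)},\qquad R_{12}=R_{11}(\Phi-i/F),\\
\Phi(y)=\sum_k\epsilon_kT_k(y),\qquad T_k(y)=2\re\frac{\gamma_k}{y-w_k},\qquad \gamma_k=\frac{-i}{F'(w_k)} .
\end{gathered}
\end{equation}
The second row of $R(y)$ is the conjugate of the first. The formula for $\Phi$ holds for all real $y$.

\emph{Step 2: convergence of $F$.} The Cauchy determinant has constant argument on $\C_+^m$. De Bruijn's identity \cite{dB} therefore gives, for bounded $\omega$,
\[
\E\prod_k\omega(w_k)=\frac{\Pf(\mathcal A_\omega(x_j,x_{j'}))}{\Pf(\mathcal A_1(x_j,x_{j'}))},\qquad
\mathcal A_\omega(x,x')=\int_{\C_+}\omega(z)\im\frac1{(x-z)(x'-\bar z)}\,d^2z .
\]
By translation and scaling, $\mathcal A_1(x,x')$ is a positive multiple of $\sgn(x'-x)$. Normalize $d^2z$ to make this multiple $1$. With the nodes in increasing order, $\Sigma=(\sgn(j'-j))$ has inverse $((-1)^{j+j'}\sgn(j'-j))$. Grouping the nodes by intervals of $S$ gives the exact identity
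\begin{equation}\label{kernel}
\begin{split}
\KK(f_1,f_2)&:=\sum_{j,j'}(\Sigma^{-1})_{jj'}f_1(x_j)f_2(x_{j'})\\
&=\int_S\int_S\sgn(t'-t)f_1'(t)f_2'(t')\,dt\,dt'-\int_S(f_1f_2'-f_1'f_2)\,dt .
\end{split}
\end{equation}
The right side is continuous in $\mathbf 1_S$ for the weak topology. This is the source of universality.

Take $y_k>1$ and $\lambda_k\in\R$. Let $H(z)=\prod_k(y_k-z)^{i\lambda_k}$ and $\omega(z)=H(z)H(\bar z)$. We claim that
\[
\mathcal B(x,x')=\frac{\mathcal A_\omega(x,x')}{H(x)H(x')}-\sgn(x'-x)
\]
is smooth near $J^2$. Only the integral over a half-disc slightly larger than the unit one needs attention. There $H(z)/(H(x)(x-z))$ is the sum of $1/(x-z)$ and a function analytic in $(x,z)$. So every term left after the subtraction has at most one singular factor. If that factor is $1/(x-z)$ or its conjugate, insert a cutoff and substitute $z\to z+x$; this shows smoothness. The same applies with $x'$. Now
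\[
\E\prod_kF(y_k)^{i\lambda_k}=P(1),\qquad
P(u)=\frac{\Pf(\Sigma+u\mathcal B)}{\Pf\Sigma},\qquad P(u)^2=\det(1+u\Sigma^{-1}\mathcal B).
\]
Expand $\mathcal B=\sum_{a,a'\in\mathbb Z}\mathcal B_{aa'}e^{iax+ia'x'}$ with rapidly decreasing coefficients. The last determinant becomes the Fredholm determinant $\det(1+u(\KK_{aa'})(\mathcal B_{aa'}))$, where $\KK_{aa'}=\KK(e^{iax},e^{ia'x})$. By \eqref{kernel}, these numbers converge and are $O((1+|a|)(1+|a'|))$. Hence $P^2$ converges locally uniformly in $u\in\C$. Since $P(0)=1$, so does $P$. The limit depends only on $\theta$.

Expanding de Bruijn's identity in $\omega-1$, as in \cite{TW}, shows that the correlation functions of $\{w_k\}$ are, up to constants, Pfaffians with entries $\KK((\cdot-z)^{-1},(\cdot-z')^{-1})$. Here $z,z'$ run over the points and their conjugates. By \eqref{kernel}, these functions are bounded away from $J$, uniformly in $n$. The one-point function is $O((\im w)^{-2})$ everywhere and $O(|w|^{-3})$ at infinity. Thus every subsequential limit of $F$ a.s.\ has only simple, nonreal zeros off $J$. The convergence of $P(1)$ now shows that $F$ converges in distribution.

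By Hurwitz's theorem, the contributions to \eqref{Rformula} of the zeros outside $N_\delta=[-1-\delta,1+\delta]\times(0,\delta]$ converge jointly with $F$.

\emph{Step 3: the zeros near $J$.} It remains to show that the zeros in $N_\delta$ contribute $o(1)$ to the two signed sums in \eqref{Rformula}, as $n\to\infty$ and then $\delta\to0$. Their part of the first sum has variance at most $C\E\sum_{w_k\in N_\delta}(\im w_k)^2\le C\delta$.

For the second sum, cover $N_\delta$ by $O(1/\delta)$ squares $\square$ of side $\delta$, and put
\[
Z_\square^2=\sum_{w_k\in\square}\Big((\re\gamma_k)^2+\delta^{-2}(\im\gamma_k\,\im w_k)^2\Big).
\]
We have
\[
T_k(y)=2\,\frac{(y-\re w_k)\re\gamma_k-\im\gamma_k\,\im w_k}{|y-w_k|^2}.
\]
Given $F$, the variance of the part of $\Phi(y)$ in question is therefore at most $C\sum_\square Z_\square^2$. It suffices to prove that $\sum_\square\E\min(1,Z_\square^2)\to0$.

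For large $n$, choose twelve nodes within $30\delta$ of $\square$, at mutual distances at least $\delta$. The last display shows that $\sum_kT_k(x_l)^2\ge cZ_\square^2/\delta^2$ for all but at most one of them. By the Paley--Zygmund inequality, each of these eleven nodes satisfies $|\Phi(x_l)|\ge c'Z_\square/\delta$ with conditional probability at least $3/16$. Since $33/16>2$, two of them do so simultaneously with conditional probability bounded below.

At a node, $\Phi(x_l)=q(x_l)/p(x_l)$ is minus the ratio of the coordinates of $\xi_l$. Adding a constant to all phases rotates all the $\xi_l$ by the same angle. Let $\angle$ be the smallest angle between the twelve lines $\R\xi_l$. Rotation invariance gives
\[
\PP(Z_\square\ge u)\le\frac{C\delta}u\,\PP\Big(\angle\le\frac{C\delta}u\Big),\qquad
\E\min(1,Z_\square^2)\le C\delta\int_0^1\PP\Big(\angle\le\frac{C\delta}u\Big)du .
\]
The squares within $\eta$ of $\pm1$ thus contribute $O(\eta)$ in total. For the other squares, Lemma \ref{decay} applies at each chosen node with $r=\delta$ and $\kappa=\kappa(\eta,\theta)$, once $n$ is large. Combine it with Lemma \ref{local}(c) and with $|\xi_l|\asymp|\xi_l|_{x_l+i}$. We get $\angle\ge\delta^{1-\kappa/5}$ with probability tending to $1$, uniformly over these squares. Their total contribution is $o(1)$. Finally let $\eta\to0$.
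\end{proof}

\section{Comparison of configurations}\label{comparison}

Throughout this section every sequence of configurations satisfies $\mathbf 1_S\to\theta$ weakly on $\T$. In particular $\max d_j\to0$.

\begin{lemma}\label{velocity}
The functional $\LL(S,\cdot)$ is $C_h$-Lipschitz for the $\ell^1$ norm. Suppose that $|v|,|v'|\le10$ and that each of $v,v'$ is carried by nodes that are $K$-regular for it. For a partition of $\T$ into arcs $I$ of length $\delta$,
\[
|\LL(S,v)-\LL(S,v')|\le C_h\sum_I|v(I)-v'(I)|+\omega_{K,h}(\delta)+o(1),
\]
where $\omega_{K,h}(\delta)\to0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Let $u=(1-\tau)v+\tau v'$ with $0<\tau<1$. A crossing moves with $\tau$ at the rate $-t\sum(v'_j-v_j)\psi_j^2/\sum u_j\psi_j^2$. By \eqref{flux},
\begin{equation}\label{derivative}
\frac{d}{d\tau}\LL(S,u)=\frac1\pi\sum_j(v_j'-v_j)\E_j\Psi,\qquad
\Psi=\int th'(t)e^{-\sum_{t'\in\Xi}h(t+t')}dt .
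\end{equation}
Since $|\Psi|\le C_h$, the first assertion follows. For the second, match the masses $v$ and $v'$ inside each arc as far as possible. By dominated convergence we may fix $\tau$. It then suffices to show that $\E_j\Psi-\E_{j'}\Psi$ is small on average over matched pairs $j,j'$.

We construct $\PP_j$ and $\PP_{j'}$ from the same uniform phases. Let $U=\diag(u_k)$, $M=U^{1/2}GU^{1/2}$ and $y_j=U^{1/2}(G+i)e_j$.

Moving $\phi_j$ to its singular value rotates $(\alpha_j,\beta_j)$ by the angle $\operatorname{arccot}G_{jj}$. The null vector has $\psi_k=G_{kj}$ for $k\ne j$, and $\psi_j=|G_{jj}+i|$. In the new coordinates $\beta$ ranges over $\psi^\perp$, and
\[
\alpha\cdot\beta=\sum_{k,l\ne j}G_{kl}\beta_k\beta_l-G_{jj}\beta_j^2 .
\]
After multiplication by $U^{1/2}$ on both sides, this form differs from $M$ by at most $2u_j|G_{jj}|+2u_j^{1/2}|U^{1/2}Ge_j|$. That tends to $0$ in probability by Lemma \ref{boole}. As at \eqref{M}, the nonzero crossings under $\PP_j$ are therefore approximately the reciprocal eigenvalues of the compression of $M$ to $(U^{1/2}\psi)^\perp$.

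It is thus enough to show that, with high probability, the $j$th coordinate of $y_j/|y_j|$ is small and the lines $\C y_j$, $\C y_{j'}$ are close. We work in the chart centred at $x_j$. There the hypothesis of Lemma \ref{decay} holds for $r\ge Kd_j$, with $\kappa=\kappa(K)$.

\emph{The part near $x_j$.} The nodes with $r<|x_k|\le2r$ have total velocity at most $CKr$. By \eqref{loewner} and \eqref{mass} at $\zeta=ir$,
\[
\sum_{r<|x_k|\le2r}u_kG_{kj}^2\preceq|\xi_j|_{ir}^2 .
\]
The function $z^{-1/2}Y(z)\xi_j$ is analytic for $|z|<d_j/2$, and its norm at $0$ is $\sqrt2|G_{jj}+i|$. Subharmonicity and Lemma \ref{local}(a) give $u_j|G_{jj}+i|^2\preceq|\xi_j|^2_{id_j}$. Apply Lemma \ref{decay} at scale $4Kr$, and sum over dyadic $r$. Outside an event of probability $C_K/|\log\rho|$, we get
\begin{equation}\label{near}
\sum_{|x_k|\le\rho}|(y_j)_k|^2\le C_K\rho^{\kappa/8}|\xi_j|_i^2 .
\end{equation}

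\emph{The part far from $x_j$.} Let $\hat\xi_j=Y(i)\xi_j/|\xi_j|_i$. Since $\det Y$ is constant,
\[
|\det(\hat\xi_j,\hat\xi_{j'})|\le\frac{|\xi_j|_{i\delta}}{|\xi_j|_i}\cdot\frac{|\xi_{j'}|_{i\delta}}{|\xi_{j'}|_i}.
\]
By Lemma \ref{decay} this tends to $0$ in probability as $n\to\infty$ and then $\delta\to0$. So the two unit vectors nearly agree up to a scalar. Fix $\rho$. By \eqref{loewner} and \eqref{mass} at $\zeta=i$, the restrictions of $y_j/|\xi_j|_i$ and $y_{j'}/|\xi_{j'}|_i$ to $\{|x_k|>\rho\}$ then nearly agree up to that scalar.

\emph{A lower bound on $|y_j|$.} For the null polynomial $g$, put $\Lambda=(|g(i)|^2+|g(-i)|^2)/|Q(i)|$. This is a quadratic function of the null vector, and it is the same in all centred charts. The measure $\psi_j^{-2}\PP_j$ does not depend on $j$. Hence $\sum_ju_j\E_j[\Lambda/\sum_ku_k\psi_k^2]$ does not depend on $u$. For $u\equiv1$, the crossings in $[0,\pi)$ correspond to an orthonormal eigenbasis of $G$. So \eqref{flux} shows that the common value is $|\ell_i|^2+|\ell_{-i}|^2$. With each $\xi_j$ taken in its own chart, this gives
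\[
\sum_ju_j\,\E\frac{|\xi_j|_i^2}{|y_j|^2}\le2 .
\]
Both $v$ and $v'$ are at most $u/\min(\tau,1-\tau)$. Thus $|y_j|\ge\varepsilon|\xi_j|_i$ except with average probability $O_\tau(\varepsilon^2)$, and likewise for $j'$.

The three estimates prove the claim when we let $n\to\infty$, $\delta\to0$, $\rho\to0$ and $\varepsilon\to0$, in this order.
\end{proof}

\begin{lemma}\label{frozen}
Suppose that $S$ and $\tilde S$ agree outside a fixed closed arc $I$. Suppose also that $v$ vanishes on a fixed neighbourhood of $I$, that $|v|$ is bounded, and that $\max v_j\to0$. Then $\LL(S,v)-\LL(\tilde S,v)\to0$.
\end{lemma}

\begin{proof}
In the setting of Lemma \ref{local}(b), up to conjugation of $\tilde G$ by signs,
\[
\tilde G_{jk}-G_{jk}=\frac{\det\big(\xi_j,(\Gamma(x_j)\Gamma(x_k)^{-1}-1)\xi_k\big)}{x_j-x_k}\qquad(x_j,x_k\in U).
\]
This follows from the formula for $g_k$. On the diagonal the quotient is read as a derivative. By \eqref{mass}, $\|\tilde M-M\|$ is at most $\eta$ times a tight random variable whenever
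\begin{equation}\label{criterion}
\|Y(i)\big(\Gamma(x)\Gamma(x')^{-1}-1\big)Y(i)^{-1}\|\le\eta\,\frac{|x-x'|}{|x-i|\,|x'-i|}
\end{equation}
near the support of $v$.

We first open a gap on each side of $I$, inside the region where $v=0$. In the chart centred at the chosen place, replace $S$ by $S\setminus(-\varepsilon,\varepsilon)$. Lemma \ref{local}(b) with $\zeta=i\varepsilon$ gives a bound on $\{|z|\ge2\varepsilon\}$. By Cauchy's estimate in the variable $\varepsilon/z$,
\[
\|Y(i\varepsilon)\big(\Gamma(x)\Gamma(x')^{-1}-1\big)Y(i\varepsilon)^{-1}\|\preceq\varepsilon\,|1/x-1/x'|
\]
uniformly near the support of $v$. Apply the last bound of Lemma \ref{decay} at the node nearest to $0$. It shows that \eqref{criterion} holds with $\eta=\varepsilon^{\kappa/5}$ with high probability. So opening the two gaps changes $\LL$ by an amount that vanishes as $n\to\infty$ and then $\varepsilon\to0$. The same is true for $\tilde S$.

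Now fix the gaps, and choose a chart in which the arc between them that contains $I$ is $J=[-1,1]$. There are no nodes with $1<|x|<\rho$, for some fixed $\rho>1$. Let $R,\tilde R$ be the transfer matrices of $S\cap J$ and $\tilde S\cap J$. By Proposition \ref{block}, we can couple the phases in $J$ so that $R^{-1}\tilde R\to1$ in probability, locally uniformly off $J$. Outside $J$ we use the same independent phases for both configurations.

By Lemma \ref{local}(b), $N=R^{-1}YY(i)^{-1}$ is analytic in $|z|<\rho$ and tight on compact subsets. Hence $\mathcal J=N^{-1}R^{-1}\tilde RN$ tends to $1$ near the circle $|z|=\sqrt\rho$. A Neumann series gives a factorization $\mathcal J=\mathcal J_{\rm out}\mathcal J_{\rm in}$. The factors are analytic outside and inside that circle respectively, and both tend to $1$. In the identity
\[
\mathcal J_{\rm out}^{-1}\,Y(i)\Gamma=\mathcal J_{\rm in}N^{-1}\tilde R^{-1}\tilde Y,
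\]
the left side is analytic outside the circle and the right side inside. So both are constant. Thus $Y(i)\Gamma(x)\Gamma(x')^{-1}Y(i)^{-1}=\mathcal J_{\rm out}(x)\mathcal J_{\rm out}(x')^{-1}$, and \eqref{criterion} holds with $\eta\to0$ in probability.
\end{proof}

\begin{prop}\label{universal}
If two deterministic sequences $(S,v)$ and $(\tilde S,\tilde v)$ satisfy \eqref{weak}, then for every $K$,
\[
|\LL(S,v)-\LL(\tilde S,\tilde v)|\le C_h\big(\mathcal E_K(S,v)+\mathcal E_K(\tilde S,\tilde v)\big)+o(1).
\]
\end{prop}

\begin{proof}
Since $\mathcal E_K$ decreases in $K$, we may assume that $1-1/K>|1-2\theta|$. By the Lipschitz bound, we may set the velocities of the irregular nodes to zero.

Partition $\T$ into arcs of length $\delta$. Let $v^1$ equal $4v$ on the first quarter of each arc and $0$ elsewhere. Let $\tilde v^3$ equal $4\tilde v$ on the third quarters and $0$ elsewhere. Let $S'$ agree with $S$ within distance $\delta/8$ of the first quarters, and with $\tilde S$ elsewhere. For large $n$, the nodes carrying $v^1$ or $\tilde v^3$ are $4K$-regular in $S'$ as well. In the chain
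\[
(S,v),\quad(S,v^1),\quad(S',v^1),\quad(S',\tilde v^3),\quad(\tilde S,\tilde v^3),\quad(\tilde S,\tilde v),
\]
the second and fourth steps cost $o(1)$ by Lemma \ref{frozen}, applied to one arc at a time. By Lemma \ref{velocity} and \eqref{weak}, each other step costs at most the stated bound plus $\omega_{4K,h}(\delta)$. Let $\delta\to0$.
\end{proof}

\section{An exactly solvable configuration}\label{solvable}

\begin{prop}\label{dual}
Let $S$ be uniformly distributed among unions of $m$ arcs of total length $2\pi\theta$. Then the eigenangles of $W$ have the same joint law as the left endpoints of these arcs.
\end{prop}

\begin{proof}
For $e\in\C P^{m-1}$, represented by a unit vector, put $r(e)=1+(e^{2\pi i\theta}-1)ee^*$. Give $(X,U,e,e')\in U(m)^2\times(\C P^{m-1})^2$ the invariant probability measure, and let
\[
\mathcal C=Xr(e)\big(UXr(e')U^{-1}\big)^{-1}\in SU(m).
\]
The involution $\iota(X,U,e,e')=(U,X,Xe',U^{-1}e)$ preserves this measure and sends $\mathcal C$ to $\mathcal C^{-1}$. Let $\nu_\varepsilon$ be the restriction of the measure to $\{\|\mathcal C-1\|<\varepsilon\}$, divided by the Haar measure of the $\varepsilon$-ball in $SU(m)$. Then $\nu_\varepsilon$ is $\iota$-invariant. We compute its vague limit $\nu$ on the open set $\mathcal O$ where $e$ is cyclic for $X$.

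The eigenangles $x$ of $X$ have density proportional to $\Delta(x)^2$, where now $\Delta(x)=\prod_{j<k}|e^{ix_j}-e^{ix_k}|$. In an eigenbasis of $X$, the weights $|e_j|^2$ are uniform on the simplex. They correspond bijectively to the eigenangles $y$ of $Xr(e)$, which interlace with $x$ and satisfy $\sum(y_j-x_j)=2\pi\theta$. The characteristic polynomial of $Xr(e)$ is affine in the weights, with Jacobian proportional to $\Delta(x)$. So $y$ has conditional density proportional to $\Delta(y)/\Delta(x)$; this is a special case of a formula in \cite{FR}.

The same holds for the eigenangles of $UXr(e')U^{-1}$. Given $X$, the law of this matrix is invariant under conjugation. By Weyl's integration formula, its density at $Xr(e)$, on the appropriate coset of $SU(m)$, is proportional to $1/(\Delta(x)\Delta(y))$. These computations also show that $\mathcal C$ is a submersion on $\mathcal O\cap\{\mathcal C=1\}$. Thus $\nu$ exists, and under it $(x,y)$ has density proportional to
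\[
\Delta(x)^2\cdot\frac{\Delta(y)}{\Delta(x)}\cdot\frac1{\Delta(x)\Delta(y)}=1 .
\]

On $\{\mathcal C=1\}$ the vectors $e,e'$ have the same weights. Hence $e'=D^{-1}e$ and $U=D'D$, where $D$ and $D'$ are unitaries commuting with $X$ and $Xr(e)$ respectively. Translating $D$ or $D'$ preserves the original measure and at most conjugates $\mathcal C$. So, given $(X,e)$, we may take $D$ and $D'$ independent and uniform.

The matrix between the two eigenbases is a diagonal rescaling of $(1/(e^{iy_k}-e^{ix_j}))$. Two unitary matrices without zero entries that differ by diagonal rescalings differ by diagonal unitaries. Thus, given $(x,y)$, the spectrum of $U$ has the law of that of $W$ for $S=\bigcup[x_j,y_j]$.

Finally, $Xe'$ is cyclic for $U$ when $D'=1$ and $D$ is generic. By analyticity it is cyclic $\nu$-almost everywhere. So $\nu$ is carried by $\mathcal O\cap\iota\mathcal O$ and is $\iota$-invariant. In particular $U$ and $X$ have the same law under $\nu$.
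\end{proof}

\begin{proof}[Proof of Theorem \ref{phases}]
Take $\tilde S$ as in Proposition \ref{dual}, with $m\to\infty$, and let $\tilde v_j=\pi/(2m)$. The flow multiplies $W$ by $e^{2\pi it/m}$. So $\Xi(\tilde S,\tilde v)$ consists of the eigenangles of $W$, extended periodically and multiplied by $-m/(2\pi)$.

The lengths of the arcs of $\tilde S$ and of its complement are two independent families of i.i.d.\ exponential variables, normalized to have sums $2\pi\theta$ and $2\pi(1-\theta)$. The whole configuration is uniformly rotated. Proposition \ref{dual} therefore gives $\Xi(\tilde S,\tilde v)\to\mathcal R_\theta$. By the strong law of large numbers, $(\tilde S,\tilde v)$ satisfies the hypotheses of the theorem.

Pass to a subsequence along which \eqref{weak} holds a.s.\ for both sequences. Take expectations in Proposition \ref{universal}, and let $K\to\infty$. The Laplace functionals of the two processes then have the same limit.
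\end{proof}

\section{Proof of the main theorem}\label{toeplitz}

Write $b=b_n$, and let $f(x)=(2b+1)^{-1/2}\sum_{|k|\le b}a_ke^{ikx}$ be the symbol of $A_n$. Put
\begin{equation}\label{Sv}
S=\{f\le E\},\qquad v_j=\frac1{2\varrho(E)|f'(x_j)|}.
\end{equation}

\begin{lemma}\label{geometry}
As $b\to\infty$, the pair \eqref{Sv} satisfies \eqref{weak} in probability with $\theta=\int_{-\infty}^E\varrho$, and $\lim_K\limsup_b\E\,\mathcal E_K=0$.
\end{lemma}

\begin{proof}
The variables $f(x),f(y)$ have variance $1$ and covariance $O(1/(b|x-y|))$. The two-dimensional Berry--Esseen theorem gives
\begin{equation}\label{BE}
\E\Big|\frac1\rho\int_x^{x+\rho}\sigma-(1-2\theta)\Big|^2\le C(b|\rho|)^{-1/2}\qquad(1/b\le|\rho|\le\pi).
\end{equation}
This proves the first limit in \eqref{weak}.

Suppose a random vector has independent coordinates with densities at most $K_0$. By \cite{RV}, each of its $d$-dimensional orthogonal projections has density at most $(CK_0)^d$. So $(f(x),f'(x)/b)$ has a uniformly bounded density. By the coarea formula and Fatou's lemma, the nodes with $|f'|<\varepsilon b$ have expected total velocity $O(\varepsilon)$.

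Let $N(x)=b^{-2}\sup_{|y-x|\le2/b}|f''(y)|$, which is bounded in $L^2$ by Sobolev's inequality. The interval $[x,x+1/b)$ contains at most $1+N(x)/\varepsilon$ nodes with $|f'|\ge\varepsilon b$. Take a continuous cutoff $\chi$ that vanishes on $[-\varepsilon,\varepsilon]$ and equals $1$ off $[-2\varepsilon,2\varepsilon]$. Put
\[
\Lambda(x)=b\sum_{x_j\in[x,x+1/b)}v_j\,\chi(f'(x_j)/b)\le C_\varepsilon(1+N(x)).
\]
For $x\ne y$, the functions $f(x+\cdot/b)$ and $f(y+\cdot/b)$ converge in $C^1$, in distribution, to independent stationary Gaussian processes with covariance $\sin t/t$. The functional $\Lambda$ is a.s.\ continuous at the limit. By the Kac--Rice formula its limiting mean is $\frac12+O(\varepsilon)$. Truncation and a variance bound now give the second limit in \eqref{weak}.

Let $\kappa=\frac12\min(\theta,1-\theta)$. Call $x$ good if $N(x)\le K$ and $|\int_x^{x+\rho}\sigma|\le(1-2\kappa)|\rho|$ for $K/b\le|\rho|\le2$. Sum \eqref{BE} over a geometric sequence of scales with ratio close to $1$. This shows that $x$ fails to be good with probability $O(K^{-1/2})$. If $x$ is good, the nodes in $[x,x+1/b)$ with $|f'|\ge\varepsilon b$ have $d_j\ge\varepsilon/(Kb)$. They are therefore $K'$-regular for some $K'=K'(K,\varepsilon)$. The Cauchy--Schwarz inequality gives $\E\,\mathcal E_{K'}\le C\varepsilon+C_\varepsilon K^{-1/4}$.
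\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The letter $B$ denotes a power of $b$ whose exponent is absolute but may change from one occurrence to the next. We choose $c$ so small that each such $B$ is at most $n^{1/4}$.

\emph{Step 1: the roots of the symbol.} Let $\Omega_L$ be the event
\[
\max_{|k|\le b}|a_k|\le Lb,\qquad |a_b|\ge\frac1{Lb},\qquad \min_x\big(|f-E|+|f'|\big)\ge\frac1{Lb^{10}} .
\]
Then $\PP(\Omega_1)\to1$. For the last condition, use a net of mesh $b^{-14}$ and the bounded density of $(f,f'/b)$.

On $\Omega_2$ the nodes are $1/B$-separated and $1/B\le v_j\le B$. Regard $f$ as a Laurent polynomial in $z=e^{ix}$, and let $\lambda$ be complex with $|\lambda-E|\le1/B$. Then $f-\lambda$ has $2m$ roots $z_j=e^{ix_j(\lambda)}$ with
\[
x_j(\lambda)=x_j+\frac{\lambda-E}{f'(x_j)}+O(B|\lambda-E|^2).
\]
It also has $b-m$ inner roots and $b-m$ outer roots. These have modulus at most $B$ and lie at distance at least $1/B$ from the unit circle. Let $P_{\rm in},P_{\rm out}$ be the monic polynomials with these roots. Near the circle their moduli lie between $e^{-B}$ and $e^B$. So their logarithmic derivatives in $z$ and $\lambda$ are at most $B$. For $\lambda=E$, the ratio $P_{\rm out}/P_{\rm in}$ has constant modulus on the circle. At this value of $\lambda$, define
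\begin{equation}\label{phi}
2\phi_j=nx_j+\gamma(x_j),\qquad \gamma(x)=bx+\arg\frac{P_{\rm out}}{P_{\rm in}}(e^{ix}).
\end{equation}

\emph{Step 2: the phases are uniform.} Write $f-E=g\prod_j\sin\frac12(\cdot-x_j)$, where $g$ is a real trigonometric polynomial of degree $b-m$ without real zeros. Use $(x_1,\dots,x_{2m},g)$ as coordinates. The Jacobian is a constant times
\[
\prod_{j<k}|\sin\tfrac12(x_j-x_k)|\prod_j|g(x_j)| .
\]
Its logarithmic derivative in $x_j$ is $f''(x_j)/(2f'(x_j))$. Also $\partial_{x_j}f=-\frac12(f-E)\cot\frac12(\cdot-x_j)$. Both are at most $B$ in modulus on $\Omega_2$.

Multiply the density of the coefficients by a $B$-Lipschitz cutoff that equals $1$ on $\Omega_1$ and $0$ off $\Omega_2$. Since the entry density has an integrable derivative, the resulting density of $(x,g)$ has $x$-gradient of $L^1$ norm at most $B$. Averaging it over the cubes of the lattice $(2\pi/n)\mathbb Z^{2m}$ therefore changes it by at most $B/n$ in $L^1$.

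Let $\hat x$ be $x$ rounded down to this lattice. Up to $o(1)$ in total variation, the vector $(nx_j\bmod2\pi)_j$ is uniform and independent of $(\hat x,g)$. The function $\gamma$ depends only on $g$. So we can construct independent uniform phases $\hat\phi_j$, independent of $(\hat x,g)$, such that with probability $1-o(1)$ all $\hat\phi_j=\phi_j+O(B/n)$ modulo $\pi$.

Define $(\hat S,\hat v)$ by \eqref{Sv} for the symbol with coordinates $(\hat x,g)$. Its nodes and velocities are within $B/n$ of the original ones. Lemma \ref{geometry} and Theorem \ref{phases} give $\Xi(\hat S,\hat v)\to\mathcal R_\theta$. Let $W(t)$ be the matrix $W$ for $\hat S$ and the phases $\hat\phi+ts\hat v$.

\emph{Step 3: the determinant.} Let $\lambda=E+t/(n\varrho(E))$, with $t$ bounded and $|\im t|\le1/B$. Widom's formula \cite[Chapter 2]{BG} states that $\det(A_n-\lambda)$ is a nonzero constant times
\[
\sum_{|I|=b}\ \prod_{k\in I}z_k^{n+b}\prod_{k\in I,\,l\notin I}(z_k-z_l)^{-1},
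\]
where $I$ runs over sets of $b$ of the $2b$ roots. Divide by the product of $z_k^{n+b}$ over the outer roots.

The terms in which $I$ omits an outer root or contains an inner root have sum $O(e^{B-n/B})$. This is immediate when all roots are $1/B$-separated. In general, that sum is symmetric, and hence analytic, in the inner roots and in the outer roots. Move the $k$th of these roots by $kw$, where $w$ runs over a small circle chosen so that all roots stay $1/B$-separated. The maximum principle then gives the same bound.

By Laplace expansion, the other terms add up to
\[
\det\Big(z_j^k,\ z_j^{n+b+k}\frac{P_{\rm out}}{P_{\rm in}}(z_j)\Big)_{j\le2m,\ 0\le k<m}
\]
times an analytic factor of modulus between $e^{-B}$ and $e^B$. By Step 1, $z_j^{n+b}(P_{\rm out}/P_{\rm in})(z_j)$ is a common constant times $e^{2i(\hat\phi_j+ts_j\hat v_j)}(1+O(B/n))$. The entries of the interpolation matrices between the $+$ and $-$ nodes are products of $O(b)$ node differences and their reciprocals. Replacing $x_j(\lambda)$ by $\hat x_j$ changes them by factors $1+O(B/n)$. The computation leading to \eqref{DW} now shows that $\det(A_n-\lambda)$ is a nonvanishing analytic function of $t$ times
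\begin{equation}\label{approx}
\det\big(1-W(t)+O(B/n)\big)+O(e^{B-n/B}).
\end{equation}

Fix $t_1<t_2$. With probability $1-O(1/b)$, neither $W(t_1)$ nor $W(t_2)$ has an eigenvalue within $b^{-2}$ of $1$. We also have $\|W'(t)\|\le B$ and $\|W(t)^{\pm1}\|\le e^{-|\im t|/B}$ for $\pm\im t>0$. So $\|(1-W(t))^{-1}\|\le B$ on the boundary of a rectangle $[t_1,t_2]\times[-1/B,1/B]$. In particular $|\det(1-W(t))|\ge e^{-B}$ there.

By \eqref{approx} and Rouch\'e's theorem, with probability $1-o(1)$ the interval $[t_1,t_2]$ contains equally many rescaled eigenvalues and points of $\Xi(\hat S,\hat v)$. This holds for any finite family of intervals, which proves the theorem.
\end{proof}

\section{Extensions to other models}\label{extensions}

Theorem \ref{phases} does not require random nodes. If $S$ consists of $m$ equal, equally spaced arcs and $v_j=\pi/(2m)$, then all nodes are $K$-regular for a fixed $K$. This gives the following result for an ensemble of the type studied numerically in \cite{B21,B25}.

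\begin{coro}
Let $0<\theta<1$, and let $D,D'$ be independent $m\times m$ diagonal matrices with independent uniform unimodular entries. Put
\[
O_{jk}=\frac{\sin\pi\theta}{m\sin\big(\pi(j-k+\theta)/m\big)} .
\]
Then the eigenangles of $O^TD'OD$, multiplied by $m/(2\pi)$, converge in distribution to $\mathcal R_\theta$. For $\theta=\frac12$ the limit is the semi-Poisson process.
\end{coro}

\begin{remark}
The bound $b_n\le n^c$ is used only in Section \ref{toeplitz}, to reduce the matrix to independent phases. We have no substitute for this reduction when $b_n$ is comparable to $n$. For full Hermitian Toeplitz matrices we conjecture that the limit is again $\mathcal R_\theta$, with $\theta=F(E)-\frac12EF'(E)$, where $F$ is the limiting eigenvalue distribution function. This is the rate at which the number of eigenvalues below a fixed unnormalized level should grow with $n$. Real symmetric matrices are not covered either, since their nodes and phases come in symmetric pairs.
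\end{remark}

\begin{thebibliography}{99}

\bibitem{bai} Bai, Z. D.: Methodologies in spectral analysis of large dimensional random matrices, a review. \textit{Statist. Sinica} \textbf{9} (1999), 611--677.

\bibitem{BaG} Barra, F. and Gaspard, P.: On the level spacing distribution in quantum graphs. \textit{J. Stat. Phys.} \textbf{101} (2000), 283--319.

\bibitem{B20} Bogomolny, E.: Spectral statistics of Toeplitz matrices. arXiv:2006.01006.

\bibitem{B21} Bogomolny, E.: Barrier billiard and random matrices. arXiv:2107.03364.

\bibitem{B22} Bogomolny, E.: Level compressibility of certain random unitary matrices. arXiv:2202.11184.

\bibitem{B25} Bogomolny, E.: Semiclassical approximation for barrier billiards. arXiv:2504.18834.

\bibitem{BGeS} Bogomolny, E., Gerland, U. and Schmit, C.: Models of intermediate spectral statistics. \textit{Phys. Rev. E} \textbf{59} (1999), R1315--R1318.

\bibitem{BoG} Bogomolny, E. and Giraud, O.: Statistical properties of structured random matrices. arXiv:2012.14322.

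\bibitem{BGS} Bogomolny, E., Giraud, O. and Schmit, C.: Random matrix ensembles associated with Lax matrices. \textit{Phys. Rev. Lett.} \textbf{103} (2009), 054103.

\bibitem{BG} B\"ottcher, A. and Grudsky, S. M.: \textit{Spectral Properties of Banded Toeplitz Matrices}. SIAM, Philadelphia, 2005.

\bibitem{dB} de Bruijn, N. G.: On some multiple integrals involving determinants. \textit{J. Indian Math. Soc.} \textbf{19} (1955), 133--151.

\bibitem{bdj} Bryc, W., Dembo, A. and Jiang, T.: Spectral measure of large random Hankel, Markov and Toeplitz matrices. \textit{Ann. Probab.} \textbf{34} (2006), 1--38.

\bibitem{chatterjee} Chatterjee, S.: Fluctuations of eigenvalues and second order Poincar\'e inequalities. \textit{Probab. Theory Related Fields} \textbf{143} (2009), 1--40.

\bibitem{FR} Forrester, P. J. and Rains, E. M.: Jacobians and rank 1 perturbations relating to unitary Hessenberg matrices. \textit{Int. Math. Res. Not.} (2006), Art. ID 48306.

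\bibitem{GS} Grenander, U. and Szeg\H{o}, G.: \textit{Toeplitz Forms and Their Applications}. University of California Press, Berkeley, 1958.

\bibitem{hm} Hammond, C. and Miller, S. J.: Distribution of eigenvalues for the ensemble of real symmetric Toeplitz matrices. \textit{J. Theoret. Probab.} \textbf{18} (2005), 537--566.

\bibitem{kargin} Kargin, V.: Spectrum of random Toeplitz matrices with band structure. \textit{Electron. Commun. Probab.} \textbf{14} (2009), 412--421.

\bibitem{LSW} Liu, D.-Z., Sun, X. and Wang, Z.-D.: Fluctuation of eigenvalues for random Toeplitz and related matrices. arXiv:1010.3394.

\bibitem{LW} Liu, D.-Z. and Wang, Z.-D.: Limit distribution of eigenvalues for random Hankel and Toeplitz band matrices. \textit{J. Theoret. Probab.} \textbf{24} (2011), 988--1001.

\bibitem{RV} Rudelson, M. and Vershynin, R.: Small ball probabilities for linear images of high-dimensional distributions. \textit{Int. Math. Res. Not.} (2015), 9594--9617.

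\bibitem{SV} Sen, A. and Vir\'ag, B.: The top eigenvalue of the random Toeplitz matrix and the sine kernel. \textit{Ann. Probab.} \textbf{41} (2013), 4050--4079.

\bibitem{TW} Tracy, C. A. and Widom, H.: Correlation functions, cluster functions, and spacing distributions for random matrices. \textit{J. Stat. Phys.} \textbf{92} (1998), 809--835.

\end{thebibliography}
\end{document}
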